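\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,cite}
\usepackage[left=2.3cm,right=2.3cm,top=3cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\ddt{\frac{\d}{\d t}}
\def\eps{\varepsilon}
\def\M{\mathcal{M}}
\def\R{\mathbb{R}}
\def\bv{\boldsymbol{v}}
\def\bU{\boldsymbol{U}}
\def\bZ{\boldsymbol{Z}}
\def\bR{\boldsymbol{R}}
\def\bF{\boldsymbol{f}}
\def\sa{\mathsf{a}}

\begin{document}

\title[Weak solutions of the primitive equations]
{Uniqueness and non-uniqueness of weak solutions\\ to the viscous primitive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the uniqueness of the finite energy weak solutions, introduced by Lions, Temam and Wang, of the primitive equations of the ocean and the atmosphere. In dimension two we prove that they are unique for all square integrable initial data, and that they satisfy the energy equality. The result covers the system with rotation and temperature in a rectangular basin, including the case of a no-slip and insulated bottom. In dimension three we show that the corresponding statement is false: there is a force in $L^1(0,T;L^2)$ which generates two distinct weak solutions from rest, both satisfying the energy equality.
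\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=\M\times I$ be a layer with horizontal section $\M$ and vertical variable $z\in I=(0,1)$. The primitive equations for the horizontal velocity $\bv=(v_1,v_2)$, the vertical velocity $w$, the pressure $p$ and the temperature $\theta$ are
\begin{equation}\label{PE}
\begin{cases}
\partial_t\bv+\bv\cdot\nabla_h\bv+w\partial_z\bv+\omega\bv^\perp+\nabla_hp=\Delta\bv+\bF,\\
\partial_zp=\theta,\qquad \mathrm{div}_h\bv+\partial_zw=0,\\
\partial_t\theta+\bv\cdot\nabla_h\theta+w\partial_z\theta=\Delta\theta+f_3,
\end{cases}
\quad\text{in }\Omega\times(0,T).
\end{equation}
Here $\nabla_h$ is the horizontal gradient, $\bv^\perp=(-v_2,v_1)$, $\omega\in\R$ is the Coriolis parameter, and $\bF=(f_1,f_2)$ and $f_3$ are given sources. The other physical constants are set equal to one. We impose $w=0$ at $z=0,1$, so that
\begin{equation}\label{w}
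w=-J\,\mathrm{div}_h\bv,\qquad \mathrm{div}_h\int_I\bv\,\d z=0,\qquad\text{where } Jg(z)=\int_0^zg(y)\,\d y.
\end{equation}
The other boundary conditions are listed in Section \ref{S3}. In the two dimensional model, $\M$ is an interval and all the unknowns depend on a single horizontal variable $x$.

A weak solution is one for which $(\bv,\theta)$ belongs to the energy class
\begin{equation}\label{class}
L^\infty(0,T;L^2(\Omega))\cap L^2(0,T;H^1(\Omega)).
\end{equation}
The question addressed in this paper is whether such a solution is determined by its data.

\subsection{Physical Background}
Large scale geophysical flows are much wider than they are deep. Their vertical momentum balance is therefore replaced by the hydrostatic relation, which leads from the Boussinesq system to \eqref{PE}. The two dimensional model describes flows that vary little in one horizontal direction, for instance along a channel or a coast (see \cite{PTZ}). In the hydrostatic approximation $w$ has no evolution equation. It is recovered from \eqref{w} at the cost of one horizontal derivative, so the nonlinearity is more singular than that of the Navier--Stokes equations.

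\subsection{Summary of Previous Results}
Global weak solutions were constructed by Lions, Temam and Wang \cite{LTW1,LTW2}. For $H^1$ data in dimension three, global strong solutions were obtained by Cao and Titi \cite{CT}, by Kobelkov \cite{Ko} and, with a no-slip bottom, by Kukavica and Ziane \cite{KZ}.

The uniqueness of weak solutions has remained open, even in dimension two (see \cite{LT,Ju}). To our knowledge, all the available results require more than finite energy. In dimension two, uniqueness is known when the vertical derivative of the datum is square integrable \cite{BGMR,BKL}, and in further classes with partial regularity \cite{Ju}. In dimension three it is known for continuous data \cite{KPRZ} and for certain bounded discontinuous data \cite{LT}. A well-posedness theory in the scaling invariant space $L^\infty(L^1)$ is developed in \cite{GGHHK}. In the opposite direction, convex integration produces non-unique generalized solutions \cite{BMT}, which are not obtained in the class \eqref{class}.

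\subsection{Main Results}
We prove the following.
\begin{itemize}
\item In dimension two, weak solutions are unique, satisfy the energy equality and depend H\"older continuously on the initial datum in a weak norm (Theorem \ref{T2}).
\item In dimension three, uniqueness fails in the same class of solutions and sources, even if the energy equality is required (Theorem \ref{T3}).
\end{itemize}

The obstacle in dimension two is the following. If $(U,W)$ is the difference of two velocity fields $(u,w)$ and $(\tilde u,\tilde w)$, the $L^2$ estimate contains the term
$$
\Big|\int_\Omega W\,\partial_z\tilde u\,U\Big|\le C\|\partial_z\tilde u\|\,\|U\|^{\frac12}\|U\|_{H^1}^{\frac32}.
$$
It closes only if $\|\partial_z\tilde u\|^4$ is integrable in time, whereas the energy controls $\|\partial_z\tilde u\|^2$.

Our starting point is Giorgini's analysis \cite{G} of the Hele-Shaw--Cahn--Hilliard system, whose velocity is also recovered from the state variable with a loss of derivatives. There, two solutions are compared in a dual norm built on the diffusion operator. The dangerous derivatives are moved by integrations by parts whose boundary terms vanish, and the borderline terms are handled by the Br\'ezis--Gallouet--Wainger inequality. We carry out this scheme in the vertical variable alone, with a dual norm of order $-\frac12$. The point of this choice is that the solutions then enter the worst terms through their $H^{1/2}$ norms on vertical segments. By the trace theorem, these norms are bounded by the $H^1(\Omega)$ norm, uniformly in $x$. Only one logarithm is lost, which an Osgood argument can afford. The vertical $H^{-1/2}$ norm was used for the anisotropic Navier--Stokes equations by Iftimie \cite{If} and Paicu \cite{Pa}. Logarithmic uniqueness estimates in dual norms appear in \cite{Pa,GMT}.

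In dimension three we use an unstable self-similar flow maintained by a force. This strategy is that of Vishik \cite{Vi} and of Albritton, Bru\'e and Colombo \cite{ABC}, and it was preceded by Ladyzhenskaya's example with swirl \cite{La}. We pass from the linearized to the nonlinear problem by Golovkin's trick (see \cite{DM}). The instability is Rayleigh's centrifugal one. For \eqref{PE} it can be decoupled from the pressure, and it reduces to an eigenvalue problem for a compact self-adjoint operator.

\medskip
\textbf{Plan of the paper.} Section \ref{S2} contains the functional tools, and Section \ref{S3} the assumptions and the notion of weak solution. Sections \ref{S4} and \ref{S5} treat dimensions two and three, respectively. Section \ref{S6} lists what remains open. A Gronwall type lemma is proved in Appendix \ref{App}.

\section{Mathematical Setting}\label{S2}

\subsection{Function spaces}
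The norm and the inner product of $L^2(\Omega)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. For functions of $z\in I$, we write $|\cdot|_s$ for the norm of $H^s(I)$, $|\cdot|_\infty$ for the supremum norm, and a prime for the derivative. Given $S\subset\partial I=\{0,1\}$, we set
$$
H^1_S=\{g\in H^1(I):g=0\text{ on }S\},\qquad
[g]_S=|g|_{1/2}+\sum_{y\in S}\Big(\int_I\frac{g(z)^2}{|z-y|}\,\d z\Big)^{\frac12}.
$$
The norm $[\cdot]_S$ is equivalent to that of the interpolation space $[L^2(I),H^1_S]_{1/2}$. See \cite[Chapter 1]{LM} for $S=\emptyset$ and $S=\partial I$. The other cases follow by a partition of unity.

\subsection{Interpolation and product inequalities}
The derivative maps $H^1(I)$ into $L^2(I)$ and $L^2(I)$ into $H^{-1}(I)$. By interpolation,
\begin{equation}\label{dual}
\Big|\int_Ig'h\Big|\le C|g|_{1/2}[h]_{\partial I},\qquad g\in H^1(I),\ h\in H_0^1(I).
\end{equation}
For $g\in H^1(I)$ and $h\in H^1_S$ we have
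\begin{equation}\label{prod}
[gh]_S\le C\big(|g|_\infty[h]_S+|g|_{1/2}|h|_\infty\big),\qquad [gh]_S\le C|g|_1[h]_S.
\end{equation}
The first inequality follows from the double integral form of the $H^{1/2}$ norm, and the second by interpolation in $h$.

Throughout the paper, $L\ge1$ is a free parameter and $\eps=\e^{-L}$. We split $g=g^\flat+g^\sharp$, where $g^\flat$ is the part of the cosine series of $g$ with indices at most $\eps^{-4}$. The Parseval and Cauchy--Schwarz inequalities give
\begin{equation}\label{split}
|g^\flat|_{1/2}\le C|g|_{1/2},\qquad |g^\flat|_\infty\le C\sqrt L\,|g|_{1/2},\qquad |g^\sharp|_0\le C\eps^2|g|_{1/2},
\end{equation}
as well as $|g^\sharp|_\infty\le C\eps^2|g|_1$. This yields the Br\'ezis--Gallouet--Wainger inequality in the form
\begin{equation}\label{BGW}
|g|_\infty\le C\big(\sqrt L\,|g|_{1/2}+\eps|g|_1\big).
\end{equation}
When $\Omega$ is a rectangle, we also use the trace and Ladyzhenskaya inequalities
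\begin{equation}\label{trace}
\sup_{x\in\M}|r(x,\cdot)|_{1/2}\le C\|r\|_{H^1},\qquad \|r\|_{L^4}^2\le C\|r\|\,\|r\|_{H^1},\qquad r\in H^1(\Omega).
\end{equation}

\subsection{Vertical diffusion operators}
For $j=1,2,3$, fix a set $S_j\subset\partial I$ and constants $\alpha_{j,0},\alpha_{j,1}\ge0$. Let
$$
H_1=\Big\{g\in L^2(I):\int_Ig=0\Big\},\qquad H_2=H_3=L^2(I),\qquad E_j=H_j\cap H^1_{S_j}.
$$
We denote by $A_j\ge1$ the self-adjoint operator in $H_j$ associated with the form
$$
\int_I(gh+g'h')+\sum_{y\in\partial I}\alpha_{j,y}\,g(y)h(y),\qquad g,h\in E_j,
$$
and we set $\Lambda_j=A_j^{1/2}$. Thus $D(\Lambda_j)=E_j$.

Fix $\eta\in C_c^\infty(I)$ with $\int_I\eta=1$. The map $\Pi g=g-\eta\int_Ig$ is a bounded projection of $L^2(I)$ onto $H_1$ and of $H^1_{S_1}$ onto $E_1$. Hence the constraint in $H_1$ does not affect interpolation, and for every $j$
\begin{equation}\label{half}
C^{-1}[g]_{S_j}\le|\Lambda_j^{1/2}g|_0\le C[g]_{S_j},\qquad g\in E_j.
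\end{equation}
Each $g\in D(A_j)$ belongs to $H^2(I)$, satisfies $\partial_ng+\alpha_{j,y}g=0$ at the points $y\in\partial I\setminus S_j$, and
\begin{equation}\label{A}
A_jg=g-g''+c,\qquad |c|+|g|_2\le C|A_jg|_0.
\end{equation}
Here $c=0$ if $j=2,3$. If $j=1$, then $c=\int_Ig''$ is the Lagrange multiplier of the constraint.

For $Q\in H_j$ we define
$$
N_j(Q)=|\Lambda_j^{-1/2}Q|_0+\eps|Q|_0.
$$
By \eqref{half} and \eqref{BGW}, the function $\phi=\Lambda_j^{-1}Q$ satisfies
\begin{equation}\label{phi}
[\phi]_{S_j}\le CN_j(Q),\qquad |\phi|_\infty\le C\sqrt L\,N_j(Q),\qquad \eps|\phi|_1\le CN_j(Q).
\end{equation}
The next lemma will control the vertical velocity.

\begin{lemma}\label{LW}
Let $S_1^c=\partial I\setminus S_1$, $G\in H_1$, $Q\in H_j$ and $\phi=\Lambda_j^{-1}Q$. Then
\begin{equation}\label{W}
|JG|_\infty\le C\sqrt L\,N_1(G),\qquad [\phi\,JG]_{S_j\cup S_1^c}\le C\sqrt L\,N_1(G)N_j(Q).
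\end{equation}
\end{lemma}

\begin{proof}
Let $g=A_1^{-1}G$, and let $\beta$ be the affine function with $\beta(0)=\alpha_{1,0}$ and $\beta(1)=-\alpha_{1,1}$. Set
$$
W_1=\beta g-g',\qquad W_2=JG-W_1.
$$
Both functions vanish on $S_1^c$. The map $g\mapsto W_1$ is bounded from $D(\Lambda_1)$ to $L^2(I)$ and from $D(\Lambda_1^2)$ to $H^1_{S_1^c}$. By interpolation and \eqref{BGW},
$$
[W_1]_{S_1^c}\le C|\Lambda_1^{3/2}g|_0\le CN_1(G),\qquad |W_1|_\infty\le C\sqrt L\,N_1(G).
$$
By \eqref{A}, $W_2$ is the sum of $Jg-\beta g$ and an affine function. The latter is determined by the condition $W_2=-W_1$ on $\partial I$. Therefore
$$
|W_2|_1\le C\big(|g|_1+|W_1|_\infty\big)\le C\sqrt L\,N_1(G),
$$
and the first bound in \eqref{W} follows. Using the first inequality in \eqref{prod} once with $S_j$ and once with $S_1^c$, we find
$$
[\phi W_1]_{S_j\cup S_1^c}\le C\big(|W_1|_\infty[\phi]_{S_j}+[W_1]_{S_1^c}|\phi|_\infty\big).
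$$
The second inequality in \eqref{prod}, together with $|W_2(z)|\le|z-y|^{1/2}|W_2|_1$ for $y\in S_1^c$, gives
$$
[\phi W_2]_{S_j\cup S_1^c}\le C|W_2|_1[\phi]_{S_j}.
$$
We conclude by \eqref{phi}.
\end{proof}

\noindent\textbf{Notation.} The constants $C$ never depend on $L$. When $J$ or a function of $A_j$ is applied to a function of $(x,z)$, it acts in $z$, and so it commutes with $\partial_x$.

\section{Assumptions and Existence of Weak Solutions}\label{S3}

In this section and the next, $\M$ is a bounded interval. We write $q=(q_1,q_2,q_3)=(v_1,v_2,\theta)$ and $u=q_1$. Our assumptions are the following.
\begin{itemize}
\item[(A1)] For $y\in\partial I$, the condition on $\M\times\{y\}$ is $q_j=0$ if $y\in S_j$, and $\partial_nq_j+\alpha_{j,y}q_j=0$ otherwise. On $\partial\M\times I$ we have $u=0$, while each of $q_2,q_3$ satisfies either the homogeneous Dirichlet or the homogeneous Neumann condition.
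\item[(A2)] For $j=1,2,3$, $q_{0,j}\in L^2(\M;H_j)$ and $f_j\in L^1(0,T;L^2(\Omega))$.
\end{itemize}
The usual oceanic conditions correspond to $S_1=S_2=\{0\}$, $S_3=\emptyset$ and $\alpha_{3,0}=0$. The constraint $\int_Iu\,\d z=0$ comes from \eqref{w} and the lateral condition.

Let $V_j$ be the space of functions in $H^1(\Omega)\cap L^2(\M;E_j)$ that satisfy the lateral Dirichlet condition for $q_j$, if there is one. Bounded functions of $A_j$ act boundedly on $V_j$. We set
\begin{gather*}
\sa_j(r,\phi)=(\nabla r,\nabla\phi)+\sum_{y\in\partial I}\alpha_{j,y}\int_\M (r\phi)(x,y)\,\d x,\\
b(u,r,\phi)=\int_\Omega\big(u\,\partial_xr+w(u)\,\partial_zr\big)\phi,\qquad w(u)=-J\partial_xu,\\
K_1q=-\omega q_2+J\partial_xq_3,\qquad K_2q=\omega q_1,\qquad K_3q=0.
\end{gather*}
Since $|w(u)|_\infty\le|\partial_xu|_0$, it follows from \eqref{trace} that $b$ is continuous on $V_1\times H^1(\Omega)\times H^1(\Omega)$. The field $(u,w(u))$ is solenoidal and tangent to $\partial\Omega$. Hence $b(u,r,\phi)=-b(u,\phi,r)$, and
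\begin{equation}\label{b}
|b(u,r,\phi)|\le\|u\|_{L^4}\|r\|_{L^4}\|\partial_x\phi\|+C\|u\|_{H^1}\|r\|_{H^1}\|\partial_z\phi\|.
\end{equation}

Let $\mathcal E_j$ be the set of functions in $L^2(0,T;V_j)$ that are weakly continuous from $[0,T]$ to $L^2(\Omega)$. A \emph{weak solution} is a triple $q$ such that $q_j\in\mathcal E_j$, $q(0)=q_0$ and
\begin{equation}\label{weak}
\ddt(q_j,\phi)+\sa_j(q_j,\phi)+b(u,q_j,\phi)=(f_j-K_jq,\phi),\qquad\forall\,\phi\in V_j,
\end{equation}
in $\mathcal D'(0,T)$, for $j=1,2,3$. No energy inequality is assumed. Under (A1)--(A2), a weak solution exists for every $T>0$ by the classical Galerkin argument \cite{LTW2,PTZ}. Our proofs do not use this fact.

\begin{remark}\label{chain}
Let $B=\Lambda_j^{-1}$ or $B=(s^2+A_j)^{-1}$. Let $Q$ be the $j$-th component of a weak solution, or a difference of functions in $\mathcal E_j$ that solve equations of the form \eqref{weak}. By \eqref{b} and \eqref{trace},
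$$
\partial_tQ\in L^2(0,T;V_j')+L^1\big(0,T;L^2(\M;E_j)'\big),\qquad
BQ\in L^2(0,T;V_j)\cap L^\infty\big(0,T;L^2(\M;E_j)\big).
$$
Extend $Q$ by even reflection in time, and let $Q^n$ be its time mollifications. Then $\langle\partial_t(Q^n-Q^m),B(Q^n-Q^m)\rangle\to0$ in $L^1(0,T)$, so $B^{1/2}Q^n$ converges in $C([0,T];L^2(\Omega))$. It follows that $(Q,BQ)$ is absolutely continuous on $[0,T]$, with derivative $2\langle\partial_tQ,BQ\rangle$. In other words, $BQ$ is an admissible test function.
\end{remark}

\section{Uniqueness of Weak Solutions in Two Dimensions}\label{S4}

We measure the distance between solutions in the norm $\|q\|_*^2=\sum_j\|\Lambda_j^{-1/2}q_j\|^2$.

\begin{theorem}\label{T2}
Let $\M$ be a bounded interval and $T>0$, and assume (A1)--(A2). Then the weak solution is unique. It belongs to $C([0,T];L^2(\Omega)^3)$ and satisfies
\begin{equation}\label{EE}
\frac12\|q_j(t)\|^2+\int_0^t\sa_j(q_j,q_j)\,\d\tau=\frac12\|q_{0,j}\|^2+\int_0^t(f_j-K_jq,q_j)\,\d\tau
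\end{equation}
for all $t\in[0,T]$ and $j=1,2,3$. If $\tilde q$ is the weak solution with the same sources and initial datum $\tilde q_0$, then
\begin{equation}\label{CD}
\|q(t)-\tilde q(t)\|_*\le C\|q_0-\tilde q_0\|_*^\gamma,\qquad\forall\,t\in[0,T].
\end{equation}
The constants $C>0$ and $\gamma\in(0,1)$ depend only on $\Omega$, $T$, the parameters of the system and bounds for the norms of the data in (A2).
\end{theorem}

\subsection{Estimates on a vertical segment}
The first lemma deals with vertical transport. Its purpose is to move a derivative onto $w$.

\begin{lemma}\label{Lcomm}
Let $w\in H_0^1(I)$, $Q\in E_j$ and $\phi=\Lambda_j^{-1}Q$. Then
\begin{equation}\label{comm}
\Big|\int_IwQ\phi'\Big|\le C|w'|_0\,|Q|_0\,|\Lambda_j^{-1/2}Q|_0.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $j$. By the spectral theorem,
$$
\phi=\frac2\pi\int_0^\infty\phi_s\,\d s\quad\text{in }H^1(I),\qquad \phi_s=(s^2+A)^{-1}Q.
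$$
By \eqref{A}, $Q=(1+s^2)\phi_s-\phi_s''+c_s$, where $c_s$ is a constant with $|c_s|\le C|A\phi_s|_0\le C|Q|_0$. Since $w$ vanishes on $\partial I$, an integration by parts gives
\begin{equation}\label{id}
\int_IwQ\phi_s'=-\int_Iw'\Big(\frac{1+s^2}2\phi_s^2-\frac12(\phi_s')^2+c_s\phi_s\Big).
\end{equation}
The embedding $H^{1/4}(I)\subset L^4(I)$ and interpolation yield
$$
(1+s^2)\|\phi_s\|_{L^4(I)}^2+\|\phi_s'\|_{L^4(I)}^2\le C(1+s^2)|\Lambda^{1/4}\phi_s|_0^2+C|\Lambda^{5/4}\phi_s|_0^2.
$$
For every $\mu\ge1$,
$$
\int_0^\infty\frac{(1+s^2+\mu^2)\mu^{1/2}}{(s^2+\mu^2)^2}\,\d s\le C\mu^{-1/2},\qquad
\frac{\mu^{1/2}}{s^2+\mu^2}\le(1+s^2)^{-3/4}.
$$
By the first bound, the two quadratic terms in \eqref{id} contribute at most $C|w'|_0|\Lambda^{-1/4}Q|_0^2$ after integration in $s$. Moreover, $|\Lambda^{-1/4}Q|_0^2\le|Q|_0|\Lambda^{-1/2}Q|_0$. By the second bound, $\int_0^\infty|\phi_s|_0\,\d s\le C|\Lambda^{-1/2}Q|_0$, which controls the term with $c_s$.
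\end{proof}

\begin{lemma}\label{Ltri}
Let $r\in H^1(I)$, $G\in H_1$, $P,Q\in H_j$ and $\phi=\Lambda_j^{-1}Q$. Then
\begin{align}
\Big|\int_IrP\phi\Big|&\le C\sqrt L\,|r|_{1/2}\,N_j(P)N_j(Q),&&j=1,2,3,\label{t1}\\
\Big|\int_I(JG)\,r'\phi\Big|&\le C\sqrt L\,|r|_{1/2}\,N_1(G)N_1(Q),&&j=1,\label{t2}\\
\Big|\int_I(JG)\,r'\phi\Big|&\le CL\big(|r|_{1/2}+|r|_\infty\big)N_1(G)N_j(Q),&&j=2,3.\label{t3}
\end{align}
\end{lemma}

\begin{proof}
To prove \eqref{t1}, split $r=r^\flat+r^\sharp$. By \eqref{split} and \eqref{phi},
$$
\Big|\int_Ir^\sharp P\phi\Big|\le C\eps^2|r|_{1/2}|P|_0|\phi|_1\le C|r|_{1/2}N_j(P)N_j(Q).
$$
By \eqref{prod}, \eqref{split} and \eqref{phi}, the function $h=r^\flat\phi$ satisfies $[h]_{S_j}\le C\sqrt L|r|_{1/2}N_j(Q)$. If $j=2,3$, then $|\int_IPh|\le CN_j(P)[h]_{S_j}$ by \eqref{half}, and \eqref{t1} follows. If $j=1$, we write
$$
\int_IPh=\int_IP\,\Pi h-\Big(\int_Ih\Big)\int_I(JP)\,\eta'.
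$$
The first term is estimated as before. The second is at most $C|r|_0|\phi|_0|JP|_\infty$, and \eqref{W} applies.

Inequality \eqref{t2} follows from \eqref{dual} and \eqref{W}, because $S_1\cup S_1^c=\partial I$.

To prove \eqref{t3}, let $F=\phi\,JG\in H_0^1(I)$. By \eqref{W} and \eqref{phi},
$$
|F|_{1/2}\le C\sqrt L\,N_1(G)N_j(Q),\qquad \eps^2|F'|_0\le CN_1(G)N_j(Q).
$$
The cutoff $\chi(z)=\min\{1,\eps^{-4}\mathrm{dist}(z,\partial I)\}$ satisfies $|1-\chi|_0\le C\eps^2$ and $|1-\chi|_1\le C\eps^{-2}$. Hence $|\chi|_{1/2}\le C$ and $[\chi]_{\partial I}\le C\sqrt L$. By \eqref{dual} and \eqref{prod},
\begin{align*}
\Big|\int_IFr'\Big|&\le\Big|\int_IF'\chi r\Big|+\Big|\int_IF'(1-\chi)r\Big|\\
&\le C|F|_{1/2}\big(\sqrt L\,|r|_\infty+|r|_{1/2}\big)+C\eps^2|F'|_0|r|_\infty.
\end{align*}
This gives \eqref{t3}.
\end{proof}

Estimate \eqref{t3} is weaker than \eqref{t2} because it allows a no-slip boundary that is also insulated. We compensate for this in Steps 3 and 5 below.

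\subsection{Proof of Theorem \ref{T2}}
We divide the argument into five steps.

\medskip
\textbf{Step 1: Energy equality.}
Let $q$ be a weak solution, and set $\phi_s=(s^2+A_j)^{-1}q_j$ and $\psi_s=s^2\phi_s$. By Remark \ref{chain},
\begin{equation}\label{EEs}
\frac12(q_j,\psi_s)\Big|_0^t+\int_0^t\big(\sa_j(q_j,\psi_s)+b(u,q_j,\psi_s)\big)\,\d\tau=\int_0^t(f_j-K_jq,\psi_s)\,\d\tau.
\end{equation}
The antisymmetry of $b$ and \eqref{id}, in which $w'=-\partial_xu$, give
$$
b(u,q_j,\psi_s)=-\int_\Omega uq_j\partial_x\psi_s-\int_\Omega\partial_xu\Big(\frac{1+s^2}{2s^2}\psi_s^2-\frac12(s\partial_z\phi_s)^2+c_s\psi_s\Big).
$$
The operators $A_j(s^2+A_j)^{-1}$ and $s\Lambda_j(s^2+A_j)^{-1}$ are uniformly bounded on $L^2(\M;H_j)$ and on $V_j$, and they tend strongly to zero as $s\to\infty$. In view of \eqref{A}, the three functions $\psi_s-q_j$, $s\partial_z\phi_s$ and $c_s$ are therefore bounded in $L^\infty(0,T;L^2)$ and tend to zero in $L^2(0,T;H^1)$. By \eqref{trace}, they also tend to zero in $L^4(\Omega\times(0,T))$. Thus
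$$
b(u,q_j,\psi_s)\to-\frac12\int_\Omega\partial_x(uq_j^2)=0\quad\text{in }L^1(0,T).
$$
Letting $s\to\infty$ in \eqref{EEs}, we obtain \eqref{EE}. In particular $\|q_j(t)\|$ is continuous, so $q_j\in C([0,T];L^2)$. Since $\|K_jq\|\le C\|q\|_{H^1}$, the Gronwall lemma bounds $q$ in the space \eqref{class} in terms of the data.

\medskip
\textbf{Step 2: The transport term.}
For $Q_j\in V_j$ we set $\phi_j=\Lambda_j^{-1}Q_j$ and
\begin{gather*}
X_j=\|\Lambda_j^{-1/2}Q_j\|,\qquad D_j^2=\|\Lambda_j^{-1/2}\partial_xQ_j\|^2+\|\Lambda_j^{1/2}Q_j\|^2,\\
\widehat X_j=X_j+\eps\|Q_j\|,\qquad\widehat D_j=D_j+\eps\|\partial_xQ_j\|.
\end{gather*}
The $L^2(\M)$ norms of $N_j(Q_j)$ and $N_j(\partial_xQ_j)$ are at most $\widehat X_j$ and $\widehat D_j$, respectively. Moreover,
\begin{equation}\label{diss}
\sa_j(Q_j,\phi_j)=D_j^2-X_j^2,\qquad \sup_{x\in\M}|Q_j(x,\cdot)|_0\le CD_j.
\end{equation}
The second relation follows from $\|Q_j\|\le D_j$ and $\partial_x|Q_j|_0^2=2\int_I\Lambda_j^{1/2}Q_j\,\Lambda_j^{-1/2}\partial_xQ_j$.

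For $u\in V_1$, an integration by parts in $z$ gives
$$
b(u,Q_j,\phi_j)=\int_\Omega u\,\partial_xQ_j\,\phi_j+\int_\Omega\partial_xu\,Q_j\phi_j-\int_\Omega w(u)Q_j\partial_z\phi_j=I_1+I_2+I_3.
$$
We apply \eqref{t1} on each vertical segment and integrate in $x$. This yields
$$
|I_1|\le C\sqrt L\,\sup_x|u|_{1/2}\,\widehat D_j\widehat X_j.
$$
In the same way, \eqref{phi} and \eqref{comm} yield
$$
|I_2|+|I_3|\le C\sqrt L\,\|\partial_xu\|\,\sup_x|Q_j|_0\,\widehat X_j.
$$
By \eqref{trace} and \eqref{diss}, we conclude that
\begin{equation}\label{transport}
|b(u,Q_j,\phi_j)|\le C\sqrt L\,\|u\|_{H^1}\widehat D_j\widehat X_j.
\end{equation}

\medskip
\textbf{Step 3: A bound for $q_2$ and $q_3$ in $L^2(0,T;L^\infty)$.}
Let $j\in\{2,3\}$. We regard \eqref{weak} as a linear equation for $q_j$, with given drift $(u,w(u))$ and given source $h=f_j-K_jq\in L^1(0,T;L^2)$.

This linear problem has at most one solution in $\mathcal E_j$. Indeed, let $Q_j$ be the difference of two solutions, and test its equation with $\phi_j$. By \eqref{diss}, \eqref{transport} and Young's inequality,
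$$
\ddt X_j^2\le CL\big(1+\|u\|_{H^1}^2+\|Q_j\|_{H^1}^2\big)\big(X_j^2+\eps^2\big),\qquad\forall\,L\ge1,
$$
where $C$ depends on $\sup_t\|Q_j\|$. The Gronwall lemma and Lemma \ref{LG} give $Q_j=0$.

Now approximate $(u,w(u))$ in $L^2(\Omega\times(0,T))$ by smooth, compactly supported solenoidal fields. Let $\mathcal S_n(t,\tau)$ be the corresponding advection--diffusion evolution operators, with the boundary conditions of $q_j$. The maximum principle and Nash's argument \cite{Na} give
$$
\|\mathcal S_n(t,\tau)\|_{L^\infty\to L^\infty}\le1,\qquad\|\mathcal S_n(t,\tau)\|_{L^1\to L^\infty}\le\frac C{t-\tau},\qquad0\le\tau<t\le T.
$$
The constant does not depend on $n$, since Nash's argument uses only the $L^1$ contraction and the energy identity for the equation and its adjoint. Hence the sublinear map $r\mapsto\|\mathcal S_n(\cdot,\tau)r\|_{L^\infty(\Omega)}$ is of weak type $(1,1)$ and of type $(\infty,\infty)$. By the Marcinkiewicz theorem, used as in \cite{Gi}, it is bounded from $L^2(\Omega)$ to $L^2(\tau,T)$.

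Let $r_n$ solve the approximate problem with datum $q_{0,j}$ and source $h$. Duhamel's formula and Minkowski's inequality give
\begin{equation}\label{Linf}
\|r_n\|_{L^2(0,T;L^\infty)}\le C\big(\|q_{0,j}\|+\|h\|_{L^1(0,T;L^2)}\big).
\end{equation}
The functions $r_n$ are also bounded in the space \eqref{class}. Since the drifts converge strongly, any weak limit solves the linear problem for bounded test functions in $V_j$, and then for all of $V_j$ by the continuity of $b$. By uniqueness, the limit is $q_j$. Thus $q_j$ satisfies the bound \eqref{Linf}.

\medskip
\textbf{Step 4: The difference of two solutions.}
Let $q,\tilde q$ be weak solutions with the same sources. Set $Q=q-\tilde q$, $U=Q_1$ and
$$
g(t)=1+\|q\|_{H^1}^2+\|\tilde q\|_{H^1}^2+\|\tilde q_2\|_{L^\infty}^2+\|\tilde q_3\|_{L^\infty}^2.
$$
By Steps 1 and 3, both $\|g\|_{L^1(0,T)}$ and $\sup_t\|Q\|$ are bounded in terms of the data. With the notation of Step 2, Remark \ref{chain} gives
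\begin{equation}\label{diff}
\frac12\ddt X_j^2+D_j^2=X_j^2-b(u,Q_j,\phi_j)-b(U,\tilde q_j,\phi_j)-(K_jQ,\phi_j).
\end{equation}
The first trilinear term is bounded by \eqref{transport}. For the horizontal part of the second, \eqref{phi} and \eqref{diss} give
$$
\Big|\int_\Omega U\partial_x\tilde q_j\,\phi_j\Big|\le C\sqrt L\,\sup_x|U|_0\,\|\partial_x\tilde q_j\|\,\widehat X_j\le C\sqrt{Lg}\,D_1\widehat X_j.
$$
For its vertical part we use \eqref{t2} or \eqref{t3} with $G=\partial_xU$ and $r=\tilde q_j$, followed by \eqref{trace}. Altogether,
\begin{equation}\label{stretch}
|b(U,\tilde q_1,\phi_1)|\le C\sqrt{Lg}\,\widehat D_1\widehat X_1,\qquad
|b(U,\tilde q_j,\phi_j)|\le CL\sqrt g\,\widehat D_1\widehat X_j\quad(j=2,3).
\end{equation}
Since $\phi_1$ has zero vertical mean, $J\phi_1(x,\cdot)\in H_0^1(I)\subset E_3$. Therefore
$$
|(J\partial_xQ_3,\phi_1)|=|(\partial_xQ_3,J\phi_1)|\le D_3\|\Lambda_3^{1/2}J\phi_1\|\le CD_3X_1.
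$$
As $\|Q_j\|\le D_j$ and $\|\phi_j\|\le X_j$, we obtain
\begin{equation}\label{lin}
|(K_1Q,\phi_1)|\le C(D_2+D_3)X_1,\qquad|(K_2Q,\phi_2)|\le CD_1X_2.
\end{equation}

\medskip
\textbf{Step 5: Conclusion.}
We give the last two components the weight $1/L$, and define
$$
X^2=X_1^2+\frac1L\big(X_2^2+X_3^2\big).
$$
The quantities $D$, $\widehat X$ and $\widehat D$ are defined in the same way. For $j=2,3$ we have
$$
\frac1L\cdot L\sqrt g\,\widehat D_1\widehat X_j\le\sqrt{Lg}\,\widehat D\widehat X,\qquad D_jX_1\le\sqrt L\,DX.
$$
Hence the weighted sum of the identities \eqref{diff}, combined with \eqref{transport}, \eqref{stretch} and \eqref{lin}, gives
$$
\frac12\ddt X^2+D^2\le X^2+C\sqrt{Lg}\,\widehat D\widehat X\le\frac14\widehat D^2+CLg\widehat X^2.
$$
Since $\widehat D^2\le2D^2+C\eps^2g$ and $\widehat X^2\le2X^2+C\eps^2$, we arrive at
$$
\ddt X^2\le C_0Lg\,\big(X^2+\e^{-2L}\big),
$$
where $C_0$ is independent of $L$. The function $\delta=\|Q\|_*^2$ does not depend on $L$, and $X^2\le\delta\le LX^2$. Therefore
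$$
\delta(t)\le L\big(\delta(\tau)+\e^{-2L}\big)\exp\Big(L\int_\tau^tC_0g\Big),\qquad0\le\tau\le t\le T,\quad L\ge1.
$$
Lemma \ref{LG} now yields \eqref{CD}, and in particular uniqueness. \qed

\begin{remark}
The proof also applies when $\M$ is a circle and $u$ satisfies the Neumann condition at $z=0,1$, which is the usual periodic setting. One takes $H_1=L^2(I)$ and requires in $V_1$ that $\int_Iu\,\d z$ be independent of $x$. Functions of $A_1$ preserve this constraint, because the constants are eigenfunctions. Lemma \ref{LW} is then needed only for $G=\partial_xU$, which has zero vertical mean.
\end{remark}

\section{Non-uniqueness of Weak Solutions in Three Dimensions}\label{S5}

Let $\M=\R^2/\mathbb Z^2$, with the conditions of (A1) at the top and at the bottom. We take $\theta\equiv0$ and $f_3=0$. Let $\mathbf V$ be the space of fields $\bv\in H^1(\Omega)^2$ that satisfy the Dirichlet conditions, if any, and the constraint in \eqref{w}. We set $\sa(\bv,\boldsymbol\phi)=\sum_{j=1}^2\sa_j(v_j,\phi_j)$ and
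$$
B(\bv,\bU)=\bv\cdot\nabla_h\bU+w(\bv)\partial_z\bU,
$$
where $w(\bv)$ is given by \eqref{w}. A weak solution is a field $\bv\in L^2(0,T;\mathbf V)$, weakly continuous in $L^2$, such that
\begin{equation}\label{weak3}
\ddt(\bv,\boldsymbol\phi)+\sa(\bv,\boldsymbol\phi)+\int_\Omega\big(B(\bv,\bv)+\omega\bv^\perp\big)\cdot\boldsymbol\phi=(\bF,\boldsymbol\phi)
\end{equation}
for all smooth $\boldsymbol\phi\in\mathbf V$.

\begin{theorem}\label{T3}
For every $\omega\in\R$ there exist $T>0$, a force $\bF\in L^1(0,T;L^2(\Omega)^2)$ and two distinct weak solutions $\bv^\pm$ of \eqref{weak3} with $\bv^\pm(0)=0$. They belong to $C([0,T];L^2)$, and to $H^1(\tau,T;L^2)\cap L^2(\tau,T;H^2)$ for every $\tau\in(0,T)$. Moreover,
\begin{equation}\label{EE3}
\frac12\|\bv^\pm(t)\|^2+\int_0^t\sa(\bv^\pm,\bv^\pm)\,\d\tau=\int_0^t(\bF,\bv^\pm)\,\d\tau,\qquad\forall\,t\in[0,T].
\end{equation}
\end{theorem}

\begin{proof}
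We translate the vertical variable so that $I=(-\frac12,\frac12)$, and we write $Y=(x,z)$ with $x\in\R^2$.

\medskip
\textbf{Step 1: An unstable vortex profile.}
Consider the operator
$$
\mathcal H=-\partial_\rho^2-\frac3\rho\partial_\rho-\frac\rho2\partial_\rho+1
$$
on the radial functions in $L^2(\R^4,\e^{\rho^2/4}\d\xi)$, where $\rho=|\xi|$. It is self-adjoint and positive, with compact inverse, since multiplication by $\e^{\rho^2/8}$ conjugates it to $-\Delta+\rho^2/16+2$. We claim that there are smooth radial functions $\Gamma$, $m_1\not\equiv0$ and $m_2$ such that $\Gamma$ is supported in $\{\rho\le1\}$ and
\begin{equation}\label{profile}
\mathcal Hm_1=2\Gamma m_2,\qquad\mathcal Hm_2=-(2\Gamma+\rho\Gamma')m_1.
\end{equation}

Choose $0\not\equiv\sigma\in C_c^\infty(0,1)$ and set $\zeta=\rho^{-1}(\rho^2\sigma^2)'$. There is an open interval on which $\zeta<0$, and $\sigma$ does not vanish there. The operator
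$$
\mathcal T=-2\sigma\mathcal H^{-1}\zeta\mathcal H^{-1}\sigma
$$
is compact and self-adjoint. Let $m\not\equiv0$ be smooth and compactly supported in that interval, and put $k=\sigma^{-1}\mathcal Hm$. In the weighted inner product, $\langle\mathcal Tk,k\rangle=-2\langle\zeta m,m\rangle>0$. Hence $\mathcal Th=\kappa^{-2}h$ for some $\kappa>0$ and $h\not\equiv0$. We define
$$
\Gamma=\kappa\sigma^2,\qquad m_1=\mathcal H^{-1}(\sigma h),\qquad m_2=-\kappa\mathcal H^{-1}(\zeta m_1).
$$
Then $2\Gamma m_2=\kappa^2\sigma\mathcal Th=\mathcal Hm_1$ and $2\Gamma+\rho\Gamma'=\kappa\zeta$, which proves \eqref{profile}. Also $m_1\not\equiv0$, because $\mathcal Th\ne0$.

By elliptic regularity, $m_1$ and $m_2$ are smooth. They belong to the weighted space and solve $\mathcal Hm_i=0$ for $\rho>1$. Interior estimates on balls of radius $1/\rho$ then show that they and all their derivatives are $O(\e^{-\rho^2/9})$.

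\medskip
\textbf{Step 2: A growing mode in the whole space.}
With $\rho=|x|/\sqrt t$, we set
$$
\bar\bv^0=\Big(\frac{\Gamma(\rho)}t-\frac\omega2\Big)x^\perp,\qquad
\boldsymbol\Phi=t\big(m_1(\rho)\,x+m_2(\rho)\,x^\perp\big),\qquad
\bU^0=\frac z{t^{3/2}}\,\e^{-\frac{z^2}{4t}}\,\boldsymbol\Phi.
$$
A direct computation gives
\begin{align*}
(\partial_t-\Delta_h)\boldsymbol\Phi&=(\mathcal Hm_1)\,x+(\mathcal Hm_2)\,x^\perp,\\
\bar\bv^0\cdot\nabla_h\boldsymbol\Phi+\boldsymbol\Phi\cdot\nabla_h\bar\bv^0+\omega\boldsymbol\Phi^\perp&=-2\Gamma m_2\,x+(2\Gamma+\rho\Gamma')m_1\,x^\perp.
\end{align*}
The vertical factor in $\bU^0$ solves the heat equation. Hence, by \eqref{profile},
\begin{equation}\label{mode}
(\partial_t-\Delta)\bU^0+\bar\bv^0\cdot\nabla_h\bU^0+\bU^0\cdot\nabla_h\bar\bv^0+\omega(\bU^0)^\perp=0\quad\text{in }\R^3\times(0,\infty).
\end{equation}
Furthermore, $\bU^0=\sqrt t\,\mathcal U(Y/\sqrt t)$. The profile $\mathcal U\not\equiv0$ is smooth and odd in $z$, and it is $O(\e^{-|Y|^2/10})$ together with all its derivatives.

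\medskip
\textbf{Step 3: Localization.}
Let $\chi\in C_c^\infty(\R^3)$ be radial, equal to $1$ for $|Y|\le1$ and to $0$ for $|Y|\ge2$. Fix $T$ with $2T^{1/4}<\frac12$, and define
$$
\bar\bv=\chi(t^{-1/4}Y)\,\bar\bv^0,\qquad\bU^a=\chi(t^{-1/4}Y)\,\bU^0,\qquad0<t\le T.
$$
We have $\mathrm{div}_h\bar\bv=0$, so $w(\bar\bv)=0$. The field $\bU^a$ is odd in $z$. Thus both fields belong to $\mathbf V$. Moreover,
\begin{equation}\label{vbar}
|\bar\bv|\le Ct^{-1/2},\qquad|\nabla\bar\bv|\le Ct^{-1},\qquad\sup_x|\partial_z\bar\bv(x,\cdot,t)|_0\le Ct^{-5/8}.
\end{equation}
The last bound holds because $\partial_z\bar\bv$ is $O(t^{-3/4})$ and is supported in $|z|\le2t^{1/4}$.

Let $\bar\bF=(\partial_t-\Delta)\bar\bv+B(\bar\bv,\bar\bv)+\omega\bar\bv^\perp$. On the cylinder $\{|x|\le\sqrt t,\ |z|\le2t^{1/4}\}$, whose volume is $Ct^{5/4}$, we have $|\bar\bF|\le Ct^{-3/2}$. Outside it, $|\bar\bv|\le Ct^{1/4}$, $|\nabla\bar\bv|\le C$ and $|\bar\bF|\le Ct^{-3/4}$. Consequently,
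\begin{equation}\label{sizes}
\|\bar\bv\|\le Ct^{1/8},\qquad\|\nabla\bar\bv\|\le Ct^{-3/8},\qquad\|\bar\bF\|\le Ct^{-7/8}.
\end{equation}
By scaling, $\|\bU^a\|_{H^2}\le C$, and $t^{-5/4}\|\bU^a(t)\|$ has a finite positive limit as $t\to0$.

The linearization at $\bar\bv$ involves the operator
$$
\mathcal B\bZ=B(\bar\bv,\bZ)+B(\bZ,\bar\bv)+\omega\bZ^\perp.
$$
By \eqref{vbar} and the inequality $|w(\bZ)|_\infty\le C|\nabla_h\bZ|_0$,
\begin{equation}\label{B}
\|\mathcal B\bZ\|\le C\big(t^{-5/8}\|\nabla\bZ\|+t^{-1}\|\bZ\|\big).
\end{equation}
Consider the error $\bR=(\partial_t-\Delta+\mathcal B)\bU^a$. It vanishes for $|Y|<t^{1/4}$, by \eqref{mode} and because $\partial_z\bar\bv=0$ there. For $|Y|\ge t^{1/4}$, the field $\bU^a$ and its derivatives are bounded by powers of $t$ times $\exp(-\frac1{10\sqrt t})$. The same holds for $w(\bU^a)$. Indeed, by oddness,
$$
w(\bU^a)(x,z)=-\int_{-1/2}^{-|z|}\mathrm{div}_h\bU^a(x,y)\,\d y,
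$$
and this integral involves only points at distance at least $|Y|$ from the origin. Hence, for some $c>0$,
\begin{equation}\label{R}
\|\bR(t)\|^2\le C\e^{-4c/\sqrt t}.
\end{equation}

\medskip
\textbf{Step 4: Removal of the error.}
We first record that, if $\bZ\in\mathbf V$ and $\sa(\bZ,\boldsymbol\phi)=(\boldsymbol h,\boldsymbol\phi)$ for all $\boldsymbol\phi\in\mathbf V$, then
\begin{equation}\label{H2}
\|\bZ\|_{H^2}\le C\big(\|\boldsymbol h\|+\|\bZ\|\big).
\end{equation}
Horizontal difference quotients give the bound for $\nabla_h\nabla\bZ$. Next, $-\Delta\bZ+\nabla_hP=\boldsymbol h$ with $P$ independent of $z$. Integrating in $z$ against a test function with integral one bounds $\nabla_hP$, and the equation then bounds $\partial_z^2\bZ$.

For $\tau\in(0,T)$, the Galerkin method gives a solution $\bZ=\bZ_\tau\in H^1(\tau,T;L^2)\cap L^\infty(\tau,T;\mathbf V)$ of the linear problem
\begin{equation}\label{Z}
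(\partial_t\bZ,\boldsymbol\phi)+\sa(\bZ,\boldsymbol\phi)+(\mathcal B\bZ,\boldsymbol\phi)=-(\bR,\boldsymbol\phi),\qquad\forall\,\boldsymbol\phi\in\mathbf V,
\end{equation}
with $\bZ(\tau)=0$. We test with $\bZ$ and with $\partial_t\bZ$. By \eqref{B}, with constants independent of $\tau$,
\begin{align*}
\ddt\|\bZ\|^2&\le Ct^{-5/4}\|\bZ\|^2+C\|\bR\|^2,\\
\ddt\sa(\bZ,\bZ)+\|\partial_t\bZ\|^2&\le Ct^{-5/4}\sa(\bZ,\bZ)+Ct^{-2}\|\bZ\|^2+C\|\bR\|^2.
\end{align*}
The Gronwall factor between times $s$ and $t>s$ is at most $\exp(Cs^{-1/4})$, and the decay in \eqref{R} dominates it. The first inequality gives $\|\bZ(t)\|^2\le C\e^{-2c/\sqrt t}$. The second then gives
\begin{equation}\label{Zb}
\|\bZ(t)\|_{H^1}^2\le C\e^{-c/\sqrt t},\qquad\int_\tau^T\big(\|\partial_t\bZ\|^2+\|\bZ\|_{H^2}^2\big)\,\d t\le C,
\end{equation}
where we have also used \eqref{H2}. We extend $\bZ_\tau$ by zero to $(0,\tau)$ and take a weak limit as $\tau\to0$. The limit $\bZ$ satisfies \eqref{Z} and \eqref{Zb} on $(0,T)$.

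The field $\bU=\bU^a+\bZ$ solves \eqref{Z} with zero right-hand side. It belongs to $C([0,T];L^2)\cap L^2(0,T;H^2)$, and $\bU(0)=0$. By \eqref{Zb}, $t^{-5/4}\|\bU(t)\|$ has a positive limit as $t\to0$, so $\bU\not\equiv0$.

\medskip
\textbf{Step 5: The two solutions.}
Following Golovkin, we set
$$
\bv^\pm=\bar\bv\pm\bU,\qquad\bF=\bar\bF+B(\bU,\bU).
$$
Since $\|B(\bU,\bU)\|\le C\|\bU\|_{W^{1,4}}^2\le C\|\bU\|_{H^2}^2$, the bounds \eqref{sizes} show that $\bF\in L^1(0,T;L^2)$. They also show that $\bv^\pm\in C([0,T];L^2)\cap L^2(0,T;\mathbf V)$, with $\bv^\pm(0)=0$. The identity
$$
B(\bv^\pm,\bv^\pm)+\omega(\bv^\pm)^\perp=B(\bar\bv,\bar\bv)+\omega\bar\bv^\perp+B(\bU,\bU)\pm\mathcal B\bU
$$
shows that both fields solve \eqref{weak3}. On $[\tau,T]$ they have the stated regularity, so they satisfy the energy equality there. Letting $\tau\to0$, we obtain \eqref{EE3}. Finally, $\bv^+-\bv^-=2\bU\not\equiv0$.
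\end{proof}

\section{Concluding Remarks}\label{S6}

For square integrable initial data and sources in $L^1(0,T;L^2)$, weak solutions of the primitive equations are unique in dimension two and need not be unique in dimension three. Theorem \ref{T2} includes the unforced problem. In contrast, the force in Theorem \ref{T3} is singular at the initial time, as in \cite{ABC}. We do not decide the three dimensional question for $\bF=0$, or for $\bF\in L^2(0,T;L^2)$. In dimension two we have used that the vertical operators commute with $\partial_x$, so basins of variable depth would require a further argument.

\appendix
\section{A Generalized Gronwall Lemma}\label{App}

The following is a form of Osgood's criterion.

\begin{lemma}\label{LG}
Let $0\le h\in L^1(0,T)$ and $\delta:[0,T]\to[0,M]$. Assume that
$$
\delta(t)\le L\big(\delta(\tau)+\e^{-2L}\big)\exp\Big(L\int_\tau^th\Big),\qquad0\le\tau\le t\le T,\quad L\ge1.
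$$
Let $n\ge2\|h\|_{L^1(0,T)}$ be a positive integer. Then $\delta(t)\le C\delta(0)^{2^{-n}}$ on $[0,T]$, where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into $n$ intervals, on each of which the integral of $h$ is at most $\frac12$. Let $\tau\le t$ lie in one of them. Since $L\le\e^{L/2}$, we have $\delta(t)\le\e^L\delta(\tau)+\e^{-L}$. If $\delta(\tau)=0$, we let $L\to\infty$. If $0<\delta(\tau)\le\e^{-2}$, we choose $\e^{-L}=\delta(\tau)^{1/2}$. Otherwise we use $\delta(t)\le M$. In all cases $\delta(t)\le C_1\delta(\tau)^{1/2}$, with $C_1=\max\{2,\e M\}$. Iterating over the intervals gives the claim.
\end{proof}

\end{document}
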